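# Agnostic Learning via Learning Thresholds Without Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the computational cost of noise in distribution-free learning. It has been known since the work of Kearns, Schapire and Sellie (1994) that an efficient agnostic learner for a class $\mathcal C$ yields an efficient noise-free (PAC) learner for richer classes, up to majority votes over $\mathcal C$. Our main contribution is the converse, a black-box polynomial-time reduction from agnostic learning to noise-free learning of thresholded sums. Thus agnostically learning $\mathcal C$ and PAC learning majorities over $\mathcal C$ are polynomially equivalent. We give three applications.

1. For circuits, formulas, branching programs, finite automata and constant-depth threshold circuits, polynomial-time PAC learning and polynomial-time agnostic learning are equivalent.
2. If DNF formulas are PAC learnable in polynomial time, then for every fixed $\gamma>0$ conjunctions are agnostically learnable in polynomial time to error $(1+\gamma)\mathrm{opt}+\varepsilon$.
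3. Unconditionally, decision trees with $\ell$ leaves over $n$ real-valued features are agnostically learnable in time $\exp(O(n^{1/3}\log^2(n\ell/\varepsilon)))$. For $\ell=\mathrm{poly}(n)$, the best earlier exponent that we know of is $\tilde O(\sqrt n)$.

The reduction adapts an idea that Hardt, Rothblum and Servedio introduced for private data release.

## 1 Introduction

In the PAC model [Val84a], a learner receives random examples whose labels agree exactly with an unknown concept from a class $\mathcal C$. In the agnostic model [Hau92, KSS94] the labels are arbitrary. The learner must come within $\varepsilon$ of $\mathrm{opt}$, the error of the best concept in $\mathcal C$. If running time is ignored, the same classes are learnable in both models. If it is not, the models appear to differ. For example, parities are PAC learnable by Gaussian elimination, while learning them with noise is a standard hard problem.

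How much harder is the agnostic problem? Kearns, Schapire and Sellie [KSS94] showed that agnostically learning conjunctions is at least as hard as PAC learning DNF. By the same argument, agnostically learning any class $\mathcal C$ is at least as hard as PAC learning the class $\mathrm{MAJ}\circ\mathcal C$ of thresholded sums of its members. We know of no matching upper bound in the literature. Even for the most expressive classes, a basic question has to our knowledge been unresolved: *would a polynomial-time PAC learner for Boolean circuits give a polynomial-time agnostic learner for them?*

**This Work.** We show that it would, and that in general noise costs exactly one majority gate.

Our starting point is the work of Hardt, Rothblum and Servedio [HRS12] on differential privacy. They have only noisy access to the average of a predicate over a database, and they want to use learners that tolerate no noise. They observe that a *threshold* of the average is unaffected by the noise whenever there is a margin. They also observe that a small subsample of the database determines this threshold. A noise-free learner for thresholded sums can therefore be run as a black box.

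We apply this idea to label noise. We group $k$ noisy examples into a small database and treat the best concept as a counting query on it. The learner's examples are entire databases, and its target is a threshold of the unknown query. Two difficulties arise.

- A larger database has a more reliable label, but it makes the target more complex, so the learner needs more examples. All of their labels must be correct.
- The learner classifies databases, whereas we need to classify single points with nearly optimal error.

The first is resolved by comparing rates. The label noise falls exponentially in $k$, while the sample size of an efficient learner grows polynomially. The second is resolved by a hybrid argument and boosting.

### 1.1 Agnostic Learning Reduces to Learning Thresholds

Throughout, learning is distribution-free, uses random examples only, and may output any efficiently evaluable hypothesis. Formal definitions are in Sections 2 and 3.1.

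**The Reduction.** In its simplest form our result is an equivalence. Its only assumption is that the class allows irrelevant variables to be added.

**Theorem 1.1 (Agnostic Learning and Learning Thresholds, Simplified).** *Let $\mathcal C$ be a family of Boolean functions that is closed under padding. Then $\mathcal C$ is efficiently agnostically learnable if and only if $\mathrm{MAJ}\circ\mathcal C$ is efficiently PAC learnable.*

**A More General Reduction.** The reduction needs much less than an efficient learner for $\mathrm{MAJ}\circ\mathcal C$. It only presents targets of the form
$$(x^1,\dots,x^k)\mapsto \mathbb I\{c(x^1)+\dots+c(x^k)\ge t\},\qquad c\in\mathcal C .$$
To reach error $(1+\gamma)\mathrm{opt}+\varepsilon$, it suffices to learn these targets from $e^{\gamma^2k/18}/20$ examples (Theorem 3.3). Our second and third applications rely on this exponential allowance.

**Related Work: Noisy and Noise-Free Learning.** Kearns and Li [KL93] run a noise-free learner on samples small enough to be clean. For a learner that uses $m$ examples, this tolerates a noise rate of about $(\log m)/m$. Hopkins, Kane, Lovett and Mahajan [HKLM22] give a general reduction from agnostic to noise-free learning. It enumerates the labelings of a sample and so takes exponential time.

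For circuits, the two models have been handled separately. Applebaum, Barak and Xiao [ABX08] prove barriers to NP-hardness for each. Agnostic learners have been derived from tolerant natural proofs [CIKK17] and from average-case algorithms for NP or for Kolmogorov complexity [HN21, GK23]. Each model is also equivalent to its own version of a refutation problem [Vad17, KoL18, LRZ26].

Our proof is short, and its individual steps have precedents. The closest is Daniely's hardness proof for halfspaces [Dan16], which lowers the noise of random XOR constraints by taking majorities of groups of them. Encoding a bit by many noisy examples also underlies encryption from noisy parities [GRS08]. Using a learner as a distinguisher goes back to Kearns and Valiant [KV94]. Our booster is a variant of those of Kalai and Kanade [KK09] and Feldman [Fel10]. What is new is the general reduction and its consequences.

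### 1.2 Applications (Part I): Classes for Which Noise Is Free

If a class can compute thresholded sums of its own members, the extra gate costs nothing.

**Theorem 1.2 (PAC Learning Equals Agnostic Learning).** *Each of the following families is efficiently agnostically learnable if and only if it is efficiently PAC learnable: Boolean circuits, Boolean formulas, branching programs, and deterministic finite automata. Moreover, an efficient PAC learner for threshold circuits of depth $d+1$ gives an efficient agnostic learner for threshold circuits of depth $d$.*

These classes are hard to learn under cryptographic assumptions [KV94]. Theorem 1.2 makes no such assumption. It says that two hardness assumptions coincide, so any proof that circuits are hard to learn agnostically also shows that they are hard to learn without noise.

### 1.3 Applications (Part II): DNF and Conjunctions

Small DNF formulas cannot compute majority, so Theorem 1.1 does not reverse the original reduction of [KSS94]. The general reduction still gives a partial converse.

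**Theorem 1.3 (From DNF to Agnostic Conjunctions).** *If DNF formulas are efficiently PAC learnable, then for every $\gamma\in(0,1]$ conjunctions over $n\ge2$ variables can be learned to error $(1+\gamma)\mathrm{opt}+\varepsilon$ in time $n^{O(\gamma^{-2}\log(2/\gamma))}\cdot\mathrm{poly}(1/\varepsilon)$.*

DNF learning therefore lies between two versions of one approximation problem. It follows from a fully polynomial approximation scheme for conjunctions [KSS94], and it implies a polynomial-time approximation scheme. We do not close the gap between the two.

**Related Work on Conjunctions.** The best polynomial-time approximation factor that we know of is roughly $n^{1/3}$ [ABS10]. DNF learning is hard under assumptions on random satisfiability [DS16] and on lattices [Var26]. By Theorem 1.3, its hardness also follows from hardness of approximating conjunctions within any one constant factor larger than 1.

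### 1.4 Applications (Part III): Decision Trees over Real Features

We also instantiate the reduction with an actual learner, namely linear programming.

**Theorem 1.4 (Agnostic Learning of Decision Trees).** *For $\varepsilon\le1/2$, decision trees over $\mathbb R^n$ with at most $\ell$ leaves and tests of the form $x_j\le a$ can be learned to error $\mathrm{opt}+\varepsilon$, with probability $9/10$, in time $\exp(O(n^{1/3}\log^2(n\ell/\varepsilon)))$.*

This covers axis-parallel boxes, for which $\ell\le2n+1$. Polynomial regression [KKMS08] gives exponent $\tilde O(\sqrt n)$. For *Boolean* features, exponent $\tilde O(n^{1/3})$ was obtained by Diakonikolas, Kane and Ren [DKR25] and by Chen, Patel and Servedio [CPS25] through direct algorithms for conjunctions. Encoding real features by Boolean ones creates about $n\ell/\varepsilon$ variables, so those results do not give Theorem 1.4 as a black box. Our proof also shows that the Boolean bound follows from polynomial threshold representations of the kind used in [KS04, HRS12].

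## 2 Preliminaries

**Learning models.** Let $\mathcal D$ be a distribution on $X\times\{0,1\}$. For $h:X\to\{0,1\}$ put $\mathrm{err}(h)=\Pr_{(x,y)\sim\mathcal D}[h(x)\ne y]$. Let $\mathrm{opt}(\mathcal C)=\inf_{c\in\mathcal C}\mathrm{err}(c)$.

A *family* $\mathcal C$ consists of classes $\mathcal C_{n,s}$ of functions on $\{0,1\}^n$ of size at most $s$. A learner receives $n,s,\varepsilon,\beta$ and independent examples from $\mathcal D$. It is *efficient* if it runs in time $\mathrm{poly}(n,s,1/\varepsilon,\log(1/\beta))$ and outputs a circuit $h$. An *agnostic learner* achieves $\mathrm{err}(h)\le\mathrm{opt}(\mathcal C_{n,s})+\varepsilon$ with probability at least $1-\beta$ for every $\mathcal D$. A *PAC learner* must do so only when $\mathrm{opt}(\mathcal C_{n,s})=0$.

**Majorities and padding.** The family $\mathrm{MAJ}\circ\mathcal C$ consists of the functions $\mathbb I\{c_1(x)+\dots+c_k(x)\ge t\}$ with $c_i\in\mathcal C_{n,s}$ and $t$ an integer. Such a function has size $ks$.

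We call $\mathcal C$ *closed under padding* if, for all $c\in\mathcal C_{n,s}$ and $i\le k$, the function $(x^1,\dots,x^k)\mapsto c(x^i)$ lies in $\mathcal C_{kn,\mathrm{poly}(n,s,k)}$. Conjunctions, parities, halfspaces and the usual circuit classes have this property.

## 3 Agnostic Learning via Learning Thresholds

Section 3.1 defines the noise-free task. Section 3.2 states the reduction, and Section 3.3 outlines its proof. In Sections 3 and 4, $X$ is a finite set and $\mathcal C$ is any class of functions $X\to\{0,1\}$.

### 3.1 Databases, thresholds, advantage

A *database* is a tuple $B=(x^1,\dots,x^k)\in X^k$.

**Definition 3.1 (Learning Thresholds).** The *$k$-thresholds over $\mathcal C$* are the functions
$$T_{c,t}(B)=\mathbb I\Big\{\sum_{i=1}^k c(x^i)\ge t\Big\},\qquad c\in\mathcal C,\quad t\in\{1,\dots,k\}.$$
An algorithm $\mathcal L$ *learns $k$-thresholds from $m$ examples in time $\tau$* if the following holds for every distribution on $X^k$ and every $k$-threshold $T$. Given $m$ independent databases labeled by $T$, with probability at least $3/4$ it outputs a hypothesis $H:X^k\to\{0,1\}$ with $\Pr[H(B)\ne T(B)]\le1/4$. Here $\tau$ bounds the input length, the running time of $\mathcal L$, and the time to evaluate $H$.

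We stop every run of $\mathcal L$ and every evaluation of $H$ after $\tau$ steps, with default output $0$. The time bound then holds on incorrectly labeled samples too.

**Definition 3.2 (Advantage).** For distributions $G_0,G_1$ on $X$ and $g:X\to\{0,1\}$, let
$$\mathrm{adv}(g)=\Pr_{x\sim G_1}[g(x)=1]-\Pr_{x\sim G_0}[g(x)=1].$$

Finally, $\mathcal C^{(\ell)}$ denotes the class of $\{0,1\}$-valued functions that are sums of between $1$ and $\ell$ members of $\mathcal C$. Thus $\mathcal C^{(1)}=\mathcal C$. We need $\ell>1$ only in Section 7.

### 3.2 Statement of the main theorem

**Theorem 3.3 (Main Result).** *Let $\gamma\in(0,1]$ and $\ell\ge1$. Suppose that*

- *an algorithm $\mathcal L$ learns $k$-thresholds over $\mathcal C$ from $m\ge1$ examples in time $\tau$, and*
- *the parameters satisfy*
$$k\ \ge\ \frac{18\,\ell^2\ln(20m)}{\gamma^2}.\tag{1}$$

*Then for all $\varepsilon,\beta\in(0,1)$ there is an algorithm that, given examples from any distribution $\mathcal D$ on $X\times\{0,1\}$, outputs with probability at least $1-\beta$ a hypothesis $h$ with*
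$$\mathrm{err}(h)\le(1+\gamma)\,\mathrm{opt}(\mathcal C^{(\ell)})+\varepsilon .$$
*The algorithm uses $\mathcal L$ as a black box. Its running time and the time to evaluate $h$ are $\mathrm{poly}(\tau,k,1/\varepsilon,\log(1/\beta))$.*

### 3.3 Informal proof overview

**From Excess Error to Advantage.** Suppose that the current hypothesis is worse than the best concept $c$ by a factor of $1+\gamma$. Boosting reweights the examples. Let $G_1$ and $G_0$ be the reweighted distributions of positive and negative points. Either a trivial update makes progress, or $c$ has advantage $\Omega(\gamma)$ between $G_1$ and $G_0$.

**From Advantage to Clean Labels.** Pick a random bit $b$, fill a database with $k$ points from $G_b$, and label it $b$. The count $\sum_ic(x^i)$ concentrates around one of two values, according to $b$. The threshold halfway between them recovers $b$ except with probability $e^{-\Omega(\gamma^2k)}$. By (1), the learner is unlikely to see even one wrong label. We need to know neither $c$ nor the threshold to produce these examples.

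**From Databases to Points.** The learned hypothesis distinguishes $G_1^k$ from $G_0^k$. Fixing all but one of its arguments gives a function of a single point with advantage $\Omega(1/k)$. This is enough for the booster to make progress.

## 4 Proof of Theorem 3.3

We first turn the threshold learner into a procedure that separates two distributions. We then place that procedure inside a booster. Assume (1) throughout.

### 4.1 Thresholds of subsamples

Call a pair of distributions $(G_0,G_1)$ *separated* if some $c\in\mathcal C$ has $\mathrm{adv}(c)\ge\gamma/(3\ell)$. A *labeled database* is a pair $(B,b)$ with $b\in\{0,1\}$ uniform and $B\sim G_b^k$.

**Lemma 4.1 (Agreement).** *If $(G_0,G_1)$ is separated, then some $k$-threshold $T$ over $\mathcal C$ satisfies $\Pr[T(B)\ne b]\le1/(20m)$.*

*Proof.* Let $c$ have advantage at least $\gamma/(3\ell)$, and put $p_b=\Pr_{G_b}[c=1]$. Take $T=T_{c,t}$ with $t=\lceil k(p_0+p_1)/2\rceil\in\{1,\dots,k\}$. Given $b$, the count $\sum_ic(x^i)$ is binomial with mean $kp_b$. If $T(B)\ne b$, the count deviates from its mean by at least $k\gamma/(6\ell)$ in a fixed direction. By Hoeffding's inequality and (1), this has probability at most $\exp(-\gamma^2k/(18\ell^2))\le1/(20m)$. ∎

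> **Figure 1: Procedure Separate$(G_0,G_1)$.**
>
> 1. Draw $m$ independent labeled databases and run $\mathcal L$ on them. Let $H$ be its output.
> 2. Choose $i\in\{1,\dots,k\}$ uniformly. Independently draw $z^1,\dots,z^{i-1}\sim G_1$ and $z^{i+1},\dots,z^k\sim G_0$.
> 3. Return the function $g(x)=H(z^1,\dots,z^{i-1},x,z^{i+1},\dots,z^k)$.

**Lemma 4.2 (Separation).** *If $(G_0,G_1)$ is separated, then with probability at least $1/(8k)$ the procedure returns a function $g$ with $\mathrm{adv}(g)\ge1/(5k)$.*

*Proof.* Let $T$ be given by Lemma 4.1. Consider an ideal run of $\mathcal L$ that uses the same databases and coins, but takes its labels from $T$. Definition 3.1 applies to this run, with the distribution $\frac12G_0^k+\frac12G_1^k$. By a union bound, the real and ideal runs coincide except with probability $1/20$.

Hence with probability at least $3/4-1/20=7/10$, the hypothesis $H$ has error at most $1/4$ with respect to $T$. Fix such an $H$. On a fresh labeled database, $\Pr[H(B)\ne b]\le1/4+1/20=3/10$.

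Let $a_i$ be the probability that $H$ accepts a database drawn from $G_1^i\times G_0^{k-i}$. Since $\Pr[H(B)\neq b]=\frac12(1-a_k)+\frac12a_0$, we have $a_k-a_0\ge2/5$. Given $i$, the expectation of $\mathrm{adv}(g)$ is $a_i-a_{i-1}$. Averaging over $i$ gives $\mathbb E[\mathrm{adv}(g)]\ge2/(5k)$.

As $\mathrm{adv}(g)\le1$, it follows that $\mathrm{adv}(g)\ge1/(5k)$ with probability at least $1/(5k)$. Finally, $\frac7{10}\cdot\frac1{5k}\ge\frac1{8k}$. ∎

### 4.2 The agnostic learner

The learner maintains a score $F:X\to\mathbb R$ and predicts $h(x)=\mathbb I\{F(x)\ge0\}$. Define
$$\phi(z)=\begin{cases}\frac12-z,&z\le0,\\ \frac12(1-z)^2,&0\le z\le1,\\ 0,&z\ge1.\end{cases}$$
The derivative $\phi'$ is $1$-Lipschitz and takes values in $[-1,0]$. The *potential* of $F$ and the *weight* of an example are
$$\Phi(F)=\mathbb E_{\mathcal D}\big[\phi\big((2y-1)F(x)\big)\big],\qquad w(x,y)=-\phi'\big((2y-1)F(x)\big).$$
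Every example that $h$ misclassifies has weight $1$. For $g:X\to\{0,1\}$ put
$$\mathrm{cor}(g)=\mathbb E_{\mathcal D}\big[w(x,y)(2y-1)(2g(x)-1)\big].$$

Let $W_b=\mathbb E[w(x,y)\,\mathbb I\{y=b\}]$ and $W=W_0+W_1$. The distribution $G_b$ is defined by rejection sampling: draw $(x,y)\sim\mathcal D$, and if $y=b$, accept $x$ with probability $w(x,y)$. Each attempt succeeds with probability $W_b$.

**Setting of parameters.** Let $\kappa$ be the largest power of two that is at most $\gamma\varepsilon/(10k)$, and put
$$R=\lfloor4/\kappa^2\rfloor+1,\qquad J=\lceil10k\ln(4R/\beta)\rceil,\qquad N_0=\lceil(2/\varepsilon)\ln(80mk^2)\rceil .$$

> **Figure 2: Algorithm AgLearn.**
>
> 1. Set $F=0$.
> 2. Repeat $R$ times:
>    - (a) Record $h=\mathbb I\{F\ge0\}$.
>    - (b) Run Separate$(G_0,G_1)$ independently $J$ times. Abandon a run if one of its draws from $G_0$ or $G_1$ takes more than $N_0$ attempts.
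>    - (c) The *candidates* are the functions returned in (b), together with $0$, $1$, $h$ and $1-h$. Using fresh examples, estimate all their values $\mathrm{cor}(g)$ to within $\kappa/4$, with total failure probability at most $\beta/(4R)$.
>    - (d) Take the candidate $g$ with the largest estimate and set $F\leftarrow F+\frac\kappa2(2g-1)$.
> 3. Using fresh examples, estimate the errors of all recorded hypotheses to within $\varepsilon/2$, with total failure probability at most $\beta/2$. Output the one with the smallest estimate.

**Analysis of the reduction.** Write $\mathrm{opt}=\mathrm{opt}(\mathcal C^{(\ell)})$. Call a round *bad* if its hypothesis has $\mathrm{err}(h)>(1+\gamma)\mathrm{opt}+\varepsilon$.

**Lemma 4.3 (Progress).** *In a bad round, conditioned on all earlier rounds, some candidate has $\mathrm{cor}(g)\ge\kappa$ with probability at least $1-\beta/(4R)$.*

*Proof.* Complementing a function negates its correlation. So we are done unless
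$$|\mathrm{cor}(h)|<\kappa\qquad\text{and}\qquad|\mathrm{cor}(1)|=|W_1-W_0|<\kappa .$$
Assume both, and write $e=\mathrm{err}(h)$. Since the round is bad, $e>\varepsilon$, and hence $\kappa\le\gamma e/10$. Also $e-\mathrm{opt}\ge\gamma e/(1+\gamma)\ge\gamma e/2$.

Every $g:X\to\{0,1\}$ satisfies
$$\mathrm{cor}(g)=W-2\,\mathbb E\big[w(x,y)\,\mathbb I\{g(x)\ne y\}\big].\tag{2}$$
For $g=h$ this reads $\mathrm{cor}(h)=W-2e$. Therefore
$$2e-\kappa\le W\le2e+\kappa,\qquad W_0,W_1\ge e-\kappa\ge\varepsilon/2 .\tag{3}$$
In particular, $G_0$ and $G_1$ are well defined. Writing $g_b=\Pr_{G_b}[g=1]$, we also have
$$\mathrm{cor}(g)=W_1(2g_1-1)-W_0(2g_0-1)=W\cdot\mathrm{adv}(g)+(W_1-W_0)(g_1+g_0-1),$$
and so
$$|\mathrm{cor}(g)-W\cdot\mathrm{adv}(g)|\le\kappa.\tag{4}$$

Let $f\in\mathcal C^{(\ell)}$ have error $\mathrm{opt}$. Since $w\le1$, equation (2) gives $\mathrm{cor}(f)\ge W-2\,\mathrm{opt}$. By (3) and (4),
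$$W\cdot\mathrm{adv}(f)\ \ge\ 2(e-\mathrm{opt})-2\kappa\ \ge\ 0.8\,\gamma e .$$
As $W\le2.1e$, we get $\mathrm{adv}(f)\ge\gamma/3$. Advantage is additive, and $f$ is a sum of at most $\ell$ members of $\mathcal C$. Hence $(G_0,G_1)$ is separated.

A run of Separate makes at most $2mk$ draws. By (3), it is abandoned with probability at most $2mk\exp(-N_0\varepsilon/2)\le1/(40k)$. By Lemma 4.2, each run therefore returns a function of advantage at least $1/(5k)$ with probability at least $1/(8k)-1/(40k)=1/(10k)$. All $J$ runs fail with probability at most $\beta/(4R)$.

By (3) and (4), the function $g$ from a successful run has $\mathrm{cor}(g)\ge\varepsilon/(5k)-\kappa\ge\kappa$. ∎

*Proof of Theorem 3.3.* With probability at least $1-\beta$, all estimates are accurate and the conclusion of Lemma 4.3 holds in every bad round. Assume this.

In a bad round, the chosen candidate has $\mathrm{cor}(g)\ge\kappa/2$. Since $\phi'$ is $1$-Lipschitz,
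$$\Phi\big(F+\tfrac\kappa2(2g-1)\big)\le\Phi(F)-\tfrac\kappa2\,\mathrm{cor}(g)+\tfrac{\kappa^2}8\le\Phi(F)-\tfrac{\kappa^2}8 .$$
The potential starts at $1/2$ and is never negative. Since $R>4/\kappa^2$, not every round is bad. The output thus has error at most $(1+\gamma)\mathrm{opt}+2\varepsilon$. Running the algorithm with $\varepsilon/2$ gives the stated bound.

By (1) we have $1/\gamma\le k$. So $R$, $J$, $N_0$ and all sample sizes are $\mathrm{poly}(\tau,k,1/\varepsilon,\log(1/\beta))$. To evaluate $F$ at a point, compute its successive values in order. Each update is a constant, is determined by the sign of the previous value, or requires one evaluation of a hypothesis of $\mathcal L$. The time bounds follow. ∎

## 5 First Application: Equivalence of the Two Models

The following theorem contains Theorem 1.1.

**Theorem 5.1.** *For a family $\mathcal C$ that is closed under padding, the following are equivalent.*

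1. *$\mathcal C$ is efficiently agnostically learnable.*
2. *$\mathrm{MAJ}\circ\mathcal C$ is efficiently PAC learnable.*
3. *The $k$-thresholds over $\mathcal C_{n,s}$ can be learned in time $\mathrm{poly}(n,s,k)$.*

*Proof.* $1\Rightarrow2$. This is the known direction [KSS94], based on the discriminator lemma [HMP+93]. Let $f=\mathbb I\{c_1+\dots+c_k\ge t\}$. Fix a distribution on inputs and put $\pi=\Pr[f=1]$. If $|\pi-1/2|\ge1/(8k)$, then a constant has error at most $1/2-1/(8k)$.

Otherwise, the conditional means of $\sum_ic_i$ given $f=1$ and given $f=0$ differ by at least $1$. So for some $i$, the numbers $p_b=\Pr[c_i=1\mid f=b]$ satisfy $p_1-p_0\ge1/k$. The error of this $c_i$ is
$$\tfrac12-\tfrac12(p_1-p_0)+(\pi-\tfrac12)(1-p_1-p_0)\le\tfrac12-\tfrac3{8k}.$$
Run the agnostic learner with $\varepsilon=1/(8k)$, and compare its output with the two constants on fresh examples. In either case, this achieves error $1/2-1/(16k)$ with high probability. Efficient learning with inverse-polynomial advantage under all distributions implies efficient PAC learning [Sch90].

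$2\Rightarrow3$. By padding, every $k$-threshold over $\mathcal C_{n,s}$ is a member of $\mathrm{MAJ}\circ\mathcal C$ on $kn$ variables, of size $\mathrm{poly}(n,s,k)$.

$3\Rightarrow1$. The learner uses $m\le(2nsk)^a$ examples for some constant $a$. With $\gamma=\varepsilon/2$ and $\ell=1$, condition (1) holds for some $k=O(\varepsilon^{-2}\log(2ns/\varepsilon))$. Theorem 3.3 gives error $(1+\varepsilon/2)\mathrm{opt}+\varepsilon/2\le\mathrm{opt}+\varepsilon$ in polynomial time. ∎

*Proof of Theorem 1.2.* An agnostic learner is in particular a PAC learner. For the converse we use $3\Rightarrow1$. It suffices to represent $T_{c,t}$ in size $\mathrm{poly}(n,s,k)$ within the family that is assumed to be PAC learnable.

For circuits and formulas, substitute $c(x^1),\dots,c(x^k)$ into a polynomial-size formula for the threshold of $k$ bits [Val84b]. For threshold circuits, add one gate on top. A branching program evaluates the $k$ copies in turn and remembers how many have accepted. An automaton reading the string $x^1x^2\cdots x^k$ stores the state of the original automaton, the position within the current point, and the count. This takes $O(snk)$ states. ∎

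**Remark 5.2.** Theorem 1.2 cannot be expected to hold for every class, as parities show. It also fails under cryptographic assumptions if membership queries are allowed. Automata are PAC learnable with queries [Ang87]. However, queries do not help in distribution-free agnostic learning [Fel09], and automata are hard to learn without them [KV94].

## 6 Second Application: Replacing the Majority Gate by an OR

Condition (1) allows the target to have size $2^{\delta k}$ for a small constant $\delta$. At that size, an OR gate can do the counting. We use the standard depth-three circuit for majority, which guesses the number of ones in each of several groups.

Circuits in this section have unbounded fan-in AND and OR gates over literals. Size is the number of gates, and $n\ge2$. Part 1 of the next theorem is Theorem 1.3.

**Theorem 6.1.** *Let $\gamma\in(0,1]$.*

1. *If DNF formulas are efficiently PAC learnable, then conjunctions can be learned to error $(1+\gamma)\mathrm{opt}+\varepsilon$ in time $n^{O(\gamma^{-2}\log(2/\gamma))}\,\mathrm{poly}(1/\varepsilon,\log(1/\beta))$.*
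2. *Let $d\ge2$. If circuits of depth $d+1$ are efficiently PAC learnable, then circuits of depth $d$ and size $s$ can be learned to error $(1+\gamma)\mathrm{opt}+\varepsilon$ in time $(n+s)^{O(\gamma^{-2}\log(2/\gamma))}\,\mathrm{poly}(1/\varepsilon,\log(1/\beta))$.*

Let $r$ divide $k$, and split $\{1,\dots,k\}$ into groups $I_1,\dots,I_{k/r}$ of size $r$.

**Lemma 6.2.** *Let $c=\bigwedge_{a\in E}e_a$ for Boolean functions $e_a$. Then $T_{c,t}$ is an OR of at most $(r+1)^{k/r}$ ANDs of functions of the form*
$$\bigvee_{i\in A}e_{a_i}(x^i),\qquad A\text{ a nonempty subset of one group},\quad a_i\in E.\tag{5}$$

*Proof.* First,
$$T_{c,t}(B)=\bigvee_{\substack{v\in\{0,\dots,r\}^{k/r}\\ \sum_jv_j\ge t}}\ \bigwedge_{j}\ \mathbb I\Big\{\sum_{i\in I_j}c(x^i)\ge v_j\Big\}.$$
Conditions with $v_j=0$ can be dropped. For $v_j\ge1$, at least $v_j$ of $r$ bits are ones exactly when every set of $r-v_j+1$ of them contains a one. So the $j$-th condition is the AND of $\bigvee_{i\in A}c(x^i)$ over all $A\subseteq I_j$ of that size. Finally, by distributivity,
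$$\bigvee_{i\in A}\ \bigwedge_{a\in E}e_a(x^i)=\bigwedge_{(a_i)\in E^A}\ \bigvee_{i\in A}e_{a_i}(x^i).$$
Merging the consecutive ANDs proves the lemma. ∎

*Proof of Theorem 6.1.* Put $S=(r+1)^{k/r}$ and $N=2k(s+2n+1)^r$, with $s=0$ in part 1.

In part 1, the $e_a$ are literals. Introduce a new variable for every clause that takes at most one literal from each point of a single group. There are at most $N$ such clauses. Their values can be computed from $B$ without knowing $c$. By Lemma 6.2, every $k$-threshold is a DNF with at most $S$ terms in the new variables.

In part 2, first consider circuits whose top gate is an AND. After merging adjacent gates of the same type, the top gate has at most $s+2n$ inputs $e_a$. Each is a literal or an OR gate of depth at most $d-1$. Each function (5) is then a single OR gate of depth at most $d-1$. So $T_{c,t}$ has depth at most $d+1$ and at most $1+S+N$ gates. Circuits whose top gate is an OR are handled by complementing the labels. We run both versions and select the better hypothesis on fresh examples.

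In both parts, the assumed PAC learner yields a learner for $k$-thresholds with $m\le\tau\le(NS)^a$. The constant $a$ does not depend on $r$ or $k$. Choose $r=O(\gamma^{-2}\log(2/\gamma))$ so that $a\ln(r+1)/r\le\gamma^2/36$. Then $a\ln S\le\gamma^2k/36$.

Next choose a multiple $k=O(\gamma^{-2}r\log(n+s))$ of $r$ so that $\ln20+a\ln N\le\gamma^2k/36$. Adding the two inequalities gives $\ln(20m)\le\gamma^2k/18$, which is (1) with $\ell=1$. It also gives $\tau\le e^{\gamma^2k/18}=(n+s)^{O(r)}$. Now apply Theorem 3.3. ∎

## 7 Third Application: Agnostic Learning of Decision Trees

Here we follow [HRS12] in fixing the database and regarding its thresholded count as a function of the query. We show that this function is the sign of a low-degree polynomial. The coefficients of that polynomial then serve as features of the database.

Let $X=\{1,\dots,M\}^n$. For $\theta\in\{0,\dots,M\}^n$, define the *one-sided box*
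$$c_\theta(x)=\mathbb I\{x_j\le\theta_j\text{ for all }j\}.$$
Encode $\theta$ by the $nM$ bits $q_{j,v}=\mathbb I\{\theta_j<v\}$, where $1\le v\le M$. Then $c_\theta(x)=1$ exactly when $q_{j,x_j}=0$ for all $j$.

### 7.1 Polynomial threshold function representations

The next lemma extends the construction of Klivans and Servedio [KS04], as used for sums in [HRS12], to ordered features. The conversion of a tree into an ordered list is due to Blum [Blu92].

**Lemma 7.1.** *Let $k\ge2$. There is $\Delta=O(n^{1/3}\log k)$ with the following property. Given $B\in X^k$ and $t\in\{1,\dots,k\}$, one can compute in time $\mathrm{poly}(k,(nM+1)^\Delta)$ a rational polynomial $A_{B,t}(q)$ of degree at most $\Delta$. For every $\theta$, its value at the encoding of $\theta$ is positive if $T_{c_\theta,t}(B)=1$ and negative otherwise.*

*Proof.* Put $u=\lceil n^{2/3}\rceil$ and $\rho=\lfloor(n/u)\ln k\rfloor+1$.

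*A decision tree.* We build a tree that queries the bits $q_{j,v}$. At a node, let $L_j$ be the largest $v$ for which $q_{j,v}$ has been answered $0$, with $L_j=0$ if there is none. Thus $\theta_j\ge L_j$. We use three terms.

- A point $x^i$ is *dead* if some $q_{j,v}$ with $v\le x^i_j$ has been answered $1$. In that case $c_\theta(x^i)=0$.
- Coordinate $j$ is *open* for $x^i$ if $x^i_j>L_j$. Every other coordinate satisfies $x^i_j\le\theta_j$.
- A point is *wide* if it is not dead and has more than $u$ open coordinates.

If no point is wide, the node is a leaf. Otherwise, some coordinate $j$ is open for at least a $u/n$ fraction of the wide points. Let $v$ be the least value of $x^i_j$ among these points, and query $q_{j,v}$.

The answer $0$ increases $L_j$ to $v$. The answer $1$ kills at least a $u/n$ fraction of the wide points. In either case, the variable is never queried again on that path. The number of wide points never increases, and $k(1-u/n)^\rho<1$. So every path contains at most $\rho$ answers equal to $1$. A leaf is determined by the set of variables answered $1$, so there are at most $(nM+1)^\rho$ leaves.

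Number the leaves in depth-first order, visiting the $1$-branch first. Let $\mu_\nu(q)$ be the product of the variables answered $1$ on the path to leaf $\nu$. The leaf reached by $q$ is the first one with $\mu_\nu(q)=1$. Indeed, the path to any earlier leaf takes the $1$-branch at a node where $q$ takes the $0$-branch.

*The leaves.* Let $C_a$ be the Chebyshev polynomial of degree $a=\lceil\sqrt u\rceil$. It satisfies $|C_a|\le1$ on $[-1,1]$ and $C_a(1+1/u)\ge1+a^2/u\ge2$. Hence
$$P(z)=\left(\frac{C_a\big((1+1/u)(1-z/u)\big)}{C_a(1+1/u)}\right)^{\lceil\log_2(4k)\rceil}$$
has degree $O(\sqrt u\log k)$. Also $P(0)=1$, and $|P(z)|\le1/(4k)$ for $z\in\{1,\dots,u\}$.

At leaf $\nu$, define
$$A_\nu(q)=\frac12-t+\sum_{i:\ x^i\text{ not dead}}P\Big(\sum_{j\text{ open for }x^i}q_{j,x^i_j}\Big).$$
Each inner sum lies in $\{0,\dots,u\}$, so $|A_\nu(q)|\le k$ for every Boolean $q$. If $\theta$ reaches leaf $\nu$, then $A_\nu(q)$ is within $1/4$ of $\frac12-t+\sum_ic_\theta(x^i)$. It therefore has the required sign and absolute value at least $1/4$.

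*Combining the leaves.* Put
$$A_{B,t}=\sum_\nu(8k)^{-\nu}\mu_\nu A_\nu .$$
Suppose that $\theta$ reaches leaf $\nu$. The earlier terms vanish. The later terms have total absolute value at most $(8k)^{-\nu}k/(8k-1)<(8k)^{-\nu}/4$. So term $\nu$ determines the sign.

The degree is $\rho+O(\sqrt u\log k)=O(n^{1/3}\log k)$. The size of the tree, the number of monomials and the bit length of the coefficients are all $\mathrm{poly}(k,(nM+1)^\Delta)$. This gives the time bound. ∎

### 7.2 Learning thresholds of boxes

**Lemma 7.2.** *For $k\ge2$, the $k$-thresholds over axis-parallel boxes in $\{1,\dots,M\}^n$ can be learned with sample size and time $\exp(O(n^{1/3}\log k\cdot\log(2nM)))$.*

*Proof.* Appending the coordinates $M+1-x_j$ turns every box into a one-sided box in dimension $2n$. Apply Lemma 7.1 in that dimension, and let $K=(2nM+1)^\Delta$. Map a database $B$ to the concatenation of the coefficient vectors of $A_{B,1},\dots,A_{B,k}$. This vector has dimension at most $kK$.

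Under this map, $T_{c_\theta,t}$ is a halfspace. Its weight vector lists the values of the monomials at the encoding of $\theta$ in the $t$-th part, and is zero elsewhere. Linear programming finds a consistent halfspace in time polynomial in the bit length of the sample. By the VC bound [BEHW89], a halfspace consistent with $O(kK)$ examples has error at most $1/4$ with probability at least $3/4$. ∎

*Proof of Theorem 1.4.* Draw $O((\ell/\varepsilon)\log(n\ell/\varepsilon))$ examples. In each coordinate, the observed values divide the line into cells, namely the values themselves and the open gaps that remain. Let $M=O((\ell/\varepsilon)\log(n\ell/\varepsilon))$ bound the number of cells. By the $\varepsilon$-net bound for intervals [BEHW89], with probability at least $19/20$ every gap in every coordinate has mass at most $\varepsilon/(2\ell)$.

Replace each feature by the index of its cell. A test $x_j\le a$ is constant on all cells except at most one gap. So every tree with at most $\ell$ leaves agrees, outside a set of mass $\varepsilon/2$, with such a tree on the grid. A tree on the grid is the sum of the indicator functions of its accepting leaves. It therefore lies in $\mathcal C^{(\ell)}$, where $\mathcal C$ is the class of boxes, including the empty box.

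Use Lemma 7.2 in Theorem 3.3 with $\gamma=\varepsilon/4$, additive error $\varepsilon/4$ and $\beta=1/20$. Since $\ln m=O(n^{1/3}\log k\cdot\log(2nM))$, condition (1) holds for some $k=(n\ell/\varepsilon)^{O(1)}$. The error is at most $\mathrm{opt}+\varepsilon$, and the time is $\exp(O(n^{1/3}\log^2(n\ell/\varepsilon)))$. ∎

## 8 Conclusion and open problems

For polynomial-time distribution-free learning from random examples, arbitrary label noise is equivalent to one extra majority gate in the target. When that gate is replaced by an OR, our reduction gives an approximation scheme whose exponent depends on the accuracy. We do not know whether this dependence is necessary.

**Open Question 8.1.** Does an efficient PAC learner for DNF yield an agnostic learner for conjunctions that runs in time $\mathrm{poly}(n,1/\varepsilon)$?

Our reduction relies on independent examples to fill its databases, which leaves the online setting open.

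**Open Question 8.2.** Does an efficient mistake-bounded learner for $\mathrm{MAJ}\circ\mathcal C$ yield an efficient no-regret learner for $\mathcal C$?
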